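\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title[Nonuniqueness in fixed angle scattering]{Nonuniqueness in fixed angle inverse scattering for H\"older continuous isotropic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
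\subjclass[2020]{Primary 35R30; Secondary 35P25, 35L05, 35Q61}
\keywords{Fixed angle inverse scattering, sound speed, nonuniqueness, rigidity, convex integration, cloaking}

\begin{document}

\begin{abstract}
We show that the scattering of one plane wave, observed in all directions and at all frequencies, does not determine a H\"older continuous sound speed $c$ in the equation $\partial_t^2U=\Div(c^2\nabla U)$. In every dimension $n\ge3$, we construct compactly supported perturbations of the constant speed, arbitrarily small in a fixed H\"older norm, that do not scatter the wave at any frequency. We also prove that no such perturbation is H\"older continuous with exponent greater than $1/3$. For Maxwell's equations, the construction gives H\"older continuous isotropic media that are invisible to a polarized plane wave at all frequencies, and an exact isotropic carpet cloak for normal incidence.
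\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Call a real function $a\in L^\infty(\R^n)$ \emph{admissible} if it has a positive lower bound and equals $1$ outside a compact set. Acoustic waves in an isotropic medium with constant bulk modulus and sound speed $\sqrt a$ satisfy $\partial_t^2U=\Div(a\nabla U)$. At wave number $k>0$, the scattering of a plane wave traveling in the direction $e_n$ is described by
\begin{equation}\label{eq:scattering}
\begin{cases}
\Div(a\nabla u)+k^2u=0&\text{in }\R^n,\\
u-\e^{\ii kx_n}&\text{is outgoing},
\end{cases}
\end{equation}
where $u\in H^1_{\rm loc}(\R^n)$. Two solutions differ by an outgoing wave with zero energy flux, so they have the same far-field pattern $u_\infty(\hat x,k)$. The fixed angle inverse scattering problem asks whether $u_\infty(\hat x,k)$, given for all $\hat x\in S^{n-1}$ and all $k>0$, determines the medium. For the sound speed this is a longstanding question; see \cite[Section~1.1]{ORS}. Its most basic case is rigidity, which asks whether the data distinguish every inhomogeneous medium from the homogeneous one.

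We say that $a$ is \emph{invisible at $k$} if \eqref{eq:scattering} has a solution equal to $\e^{\ii kx_n}$ outside a ball. By Rellich's lemma, this means that $u_\infty(\cdot,k)=0$. A counterexample to rigidity must satisfy this condition for a continuum of wave numbers with a single scalar function of $x$. The usual source of invisible media, a compactly supported change of variables, produces anisotropic coefficients. If $a$ is to be continuous, reflectionless interfaces are not available either. Moreover, we shall see that all sufficiently regular media are excluded by a conservation law.

\subsection{Related results}

For the operator $\partial_t^2-\Delta+q(x)$, two plane waves from opposite directions determine a smooth compactly supported potential, and one wave suffices under symmetry assumptions \cite{RS1,RS2}. Results for sound speeds close to a constant in a $C^m$ norm are given in \cite{Romanov,MPS}. The problem is formulated in \cite{ORS} for the wave operator of a smooth metric $g$ with a smooth weight $m$; our operator corresponds to $g=a^{-1}I$ and $m=a^{n/2}$. That paper proves rigidity, with no smallness or convexity assumption, for $\rho\partial_t^2-\Delta$ from one plane wave and for $\partial_t^2-\Delta_g$ from $n(n+1)/2$ plane waves.

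Non-scattering at individual wave numbers is surveyed in \cite{CV}. A smooth strictly convex planar inclusion with constant refractive index can fail to scatter a given plane wave at only finitely many wave numbers \cite{VX}; see also \cite{HV}. Counterexamples to uniqueness for one plane wave at one frequency appear in the recent preprints \cite{OneWave,ManyMedia}. Media that are non-scattering at all frequencies are exhibited in \cite[Section~3]{CVX} and \cite[Section~3]{CHLX}. These examples are the closest to ours, and they are anisotropic. At zero frequency, nonuniqueness in Calder\'on's problem for bounded measurable scalar conductivities is obtained in \cite{OpenAI}.

The use of changes of variables to hide an inhomogeneity goes back to \cite{KV} and underlies the cloaks of \cite{GLU,PSS}. Isotropic approximations of such cloaks are constructed in \cite{GKLU}. Among devices for restricted illumination, the exact unidirectional cloak of \cite{XCWK} is anisotropic, the isotropic carpet cloak of \cite{LP} is approximate, and the isotropic three-dimensional design of \cite{ULS} works in the limit of geometrical optics.

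Our construction is a convex integration scheme in the tradition of \cite{Nash,CDS}. For convex integration under a determinant constraint, see \cite{MS}. Continuous solutions of certain one-dimensional hyperbolic systems are constructed in \cite{CVY}, and a quasilinear Lam\'e system is treated in \cite{MQ}. The equation that arises here is the $0$-Laplace equation, whose hyperbolic character was used in \cite{Bal} for an inverse problem with interior data.

\subsection{Main results}

We write $\norm{\cdot}_\infty$ for the supremum norm on $\R^n$, and $C^\alpha$ and $C^{1,\alpha}$ for the usual H\"older spaces. Throughout the paper,
\[
\alpha_0=1/2000.
\]
This value has not been optimized.

\begin{theorem}\label{thm:main}
Let $n\ge3$, let $B\subset\R^n$ be an open ball, and let $\gamma>0$. There is an admissible $a\in C^{\alpha_0}(\R^n)$ with
\[
\supp(a-1)\subset B,\qquad 0<\norm{a-1}_{C^{\alpha_0}}<\gamma,
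\]
which is invisible at every $k>0$. More precisely, there is a real function $s$, with $s-x_n\in C^{1,\alpha_0}(\R^n)$ compactly supported in $B$, such that
\begin{equation}\label{eq:exact-wave}
\Div(a\nabla\e^{\ii ks})+k^2\e^{\ii ks}=0\quad\text{in }\R^n,\qquad k\in\C.
\end{equation}
\end{theorem}

Thus uniqueness and rigidity fail in every $C^{\alpha_0}$ neighborhood of the homogeneous medium. Replacing $k$ by $-k$ in \eqref{eq:exact-wave} shows that a second plane wave from the opposite direction does not help. Some restriction on the exponent is necessary.

\begin{theorem}\label{thm:rigidity}
Let $n\ge2$ and $1/3<\alpha<1$. If an admissible $a\in C^\alpha(\R^n)$ is invisible at infinitely many wave numbers in a bounded interval, then $a\equiv1$.
\end{theorem}

Corollary~\ref{cor:layered} extends the nonuniqueness to every layered background and to the time-dependent wave and heat equations. Theorem~\ref{thm:maxwell} is the counterpart of Theorem~\ref{thm:main} for Maxwell's equations, and Corollary~\ref{cor:carpet} gives the carpet cloak.

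We do not decide rigidity for $\alpha_0<\alpha\le1/3$, or for small exponents in dimension two. We also do not settle uniqueness between two arbitrary smooth media. The counterexamples use the divergence form of the operator and make no assertion about $\rho\partial_t^2-\Delta$ or $\partial_t^2-\Delta+q$.

\subsection{Ideas of the proof}

The exponentials $\e^{\ii ks}$ solve the equation for all $k$ exactly when
\begin{equation}\label{eq:system}
\Div(a\nabla s)=0,\qquad a|\nabla s|^2=1.
\end{equation}
This removes the frequency from the problem. Eliminating $a$ gives $\Div(\nabla s/|\nabla s|^2)=0$, a quasilinear wave equation in which $x_n$ plays the role of time. We need a $C^1$ solution that differs from $x_n$ only on a compact set. We obtain it from a volume-preserving diffeomorphism $X$ for which $\partial_nX$ is orthogonal to $\partial_1X,\dots,\partial_{n-1}X$.

Suppose that this orthogonality holds up to an error of size $\delta$. We compose $X$ with the flow of a rapidly oscillating divergence-free field whose gradient has size about $\delta^{1/2}$. Its wave vectors are characteristic for the linearized problem, so it has no effect to first order. The amplitudes are chosen so that the mean of the quadratic terms cancels the error.

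The oscillating quadratic terms are as large as the error itself, and they are the main obstacle. As in weakly nonlinear geometrical optics \cite{HMR}, the interaction of two nonparallel waves is nonresonant and can be removed by a corrector. The second harmonic of each wave is again characteristic and cannot be removed in this way. A square wave would avoid this term, but it would make $a$ discontinuous. We instead spread the correction over about $N$ directions. Random phases then reduce the sum of the second harmonics by a factor close to $N^{-1/2}$ in the supremum norm, while the small denominators in the correctors cost only powers of $N$. Taking $N$ to be a small power of $1/\delta$ gives superlinear convergence, and hence a H\"older estimate. The supply of directions is where $n\ge3$ is used.

For Theorem~\ref{thm:rigidity}, an expansion at $k=0$ shows that \eqref{eq:system} is also necessary. Above the exponent $1/3$, its solutions conserve an energy, which forces $s=x_n$.

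\medskip\noindent\textbf{Organization of the paper.}
Theorem~\ref{thm:main} is proved in Section~\ref{sec:construction}. Layered backgrounds and time-dependent data are treated in Section~\ref{sec:layered}, and Maxwell's equations in Section~\ref{sec:maxwell}. Section~\ref{sec:rigidity} contains the proof of Theorem~\ref{thm:rigidity}.

\section{Construction of invisible media}\label{sec:construction}

In this section $n\ge3$, and the constants $c,C>0$ depend only on $n$ unless stated otherwise. We write $\xi=(\xi',\xi_n)$ and $\xi\odot\eta=\xi\eta^T+\eta\xi^T$. Matrices carry the operator norm. For a real symmetric matrix $G$, put
\[
\Pi(G)=(G_{1n},\dots,G_{n-1,n})\in\R^{n-1},
\]
so that $\Pi(\xi\odot\beta)=\beta_n\xi'+\xi_n\beta'$. Let $\mathcal G$ be the set of real symmetric matrices with $|G-I|\le1/2$. For a map $X:\R^n\to\R^n$, set $g_X=DX^TDX$.

\subsection{Reduction to volume-preserving maps}

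\begin{lemma}\label{lem:reduction}
Let $X$ be a $C^1$ diffeomorphism of $\R^n$ which equals the identity outside a compact set $K$ and satisfies
\begin{equation}\label{eq:geometric}
\det DX=1,\qquad \Pi(g_X)=0.
\end{equation}
Put $Y=X^{-1}$, $s=Y_n$, and $a=|\partial_nX|^2\circ Y$. Then $a=1$ and $s=x_n$ outside $K$, and \eqref{eq:system} and \eqref{eq:exact-wave} hold. If $a\equiv1$, then $X=\id$.
\end{lemma}

\begin{proof}
Differentiating $s(X(y))=y_n$ shows that $(\nabla s)\circ X$ is orthogonal to $\partial_1X,\dots,\partial_{n-1}X$ and has inner product $1$ with $\partial_nX$. By \eqref{eq:geometric}, it equals $\partial_nX/|\partial_nX|^2$. Hence $a|\nabla s|^2=1$ and $(a\nabla s)\circ X=\partial_nX$. For $f\in L^2_{\rm loc}(\R)$ and $\varphi\in C_c^1(\R^n)$, the substitution $x=X(y)$ gives
\begin{equation}\label{eq:transfer}
\int f(s)\,a\nabla s\cdot\nabla\varphi\,dx=\int f(y_n)\,\partial_n(\varphi\circ X)\,dy.
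\end{equation}
Taking $f=1$ proves $\Div(a\nabla s)=0$. Taking $f(z)=\ii k\e^{\ii kz}$ and integrating by parts in $y_n$ proves \eqref{eq:exact-wave}.

If $a\equiv1$, then $s-x_n$ is harmonic and compactly supported, so $s=x_n$. It follows that $\partial_nX=e_n$, and integration along vertical lines gives $X=\id$.
\end{proof}

The rest of the section establishes the following existence result.

\begin{proposition}\label{prop:maps}
Let $v_0\in C_c^\infty(B;\R^n)$ be divergence-free. For every sufficiently small $t>0$, there is a $C^{1,\alpha_0}$ diffeomorphism $X^t$ of $\R^n$ which satisfies \eqref{eq:geometric} and equals the identity outside a compact subset of $B$. As $t\to0$,
\begin{equation}\label{eq:maps}
\norm{X^t-\id-tv_0}_\infty=O(t^2),\qquad \norm{X^t-\id}_{C^{1,\alpha_0}}\to0.
\end{equation}
\end{proposition}

\subsection{Characteristic waves and their phases}

We use $2^n$ disjoint families of waves, so that neighboring cubes of a lattice never share a direction.

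\begin{lemma}\label{lem:waves}
For every sufficiently large integer $N$, there are disjoint sets $J_\sigma$, $\sigma\in\{0,1\}^n$, of positive integers not exceeding $CN$, and vectors $\xi_j=\xi_j(G)$ and $b_j=b_j(G)$ in $\R^n$, defined for $j\in\bigcup_\sigma J_\sigma$ and $G\in\mathcal G$, with the following properties.
\begin{enumerate}[(i)]
\item One has $1\le|\xi_j|\le CN$, $|b_j|\le C$, $\xi_j\cdot b_j=0$, and $\Pi(\xi_j\odot Gb_j)=0$.
\item The vectors $q_j=(b_j\cdot Gb_j)\,\Pi(\xi_j\xi_j^T)$ satisfy $|q_j|\le C$. For every $\sigma$ and every $f\in\R^{n-1}$, there are weights $0\le w_j\le C|f|/N$ such that $\sum_{j\in J_\sigma}w_jq_j=f$.
\item Let $j\ne l$, let $G,\widetilde G\in\mathcal G$ satisfy $|G-\widetilde G|\le N^{-5}$, and put $\eta=\xi_j(G)\pm\xi_l(\widetilde G)$. Then $|\eta|\ge1$, and for every $f\in\R^{n-1}$ there is $z\in\R^n$ with
\[
\Pi(\eta\odot Gz)=f,\qquad \eta\cdot z=0,\qquad |z|\le CN^4|f|.
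\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $n-1\ge2$, there is an antisymmetric matrix $\Omega$ on $\R^{n-1}$ with no zero column. For a small $t_0>0$, the $2(n-1)$ arcs $t\mapsto\pm\e^{t\Omega}e_i$, $0\le t\le t_0$, are disjoint and bi-Lipschitz. Evaluate them at $2^nN$ equally spaced values of $t$, and number the resulting unit vectors consecutively as $\vartheta_1,\vartheta_2,\dots$. Then $|\vartheta_j-\vartheta_l|\ge c/N$ for $j\ne l$. Assign $N$ of the values of $t$ to each $\sigma$, and let $J_\sigma$ consist of the corresponding indices. Each value of $t$ contributes an orthonormal basis together with its negative, so
\begin{equation}\label{eq:frame}
\sum_{j\in J_\sigma}(f\cdot\vartheta_j)_+\,\vartheta_j=Nf.
\end{equation}

Let $\Gamma=G^{-1}$, and let $\Gamma'$ be its upper left block of size $n-1$. Define
\[
P(\eta)=\eta'\cdot\Gamma'\eta'-\Gamma_{nn}\eta_n^2.
\]
Because $\Gamma$ is symmetric,
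\begin{equation}\label{eq:symbol}
\eta\cdot\Gamma(-\eta',\eta_n)=-P(\eta).
\end{equation}
Set
\[
\omega_j=\Big(\frac{\Gamma_{nn}}{\vartheta_j\cdot\Gamma'\vartheta_j}\Big)^{1/2}\vartheta_j,\qquad
\xi_j=j(\omega_j,1),\qquad b_j=j^{-1}\Gamma(-\omega_j,1).
\]
Then $c\le|\omega_j|\le C$ and $P(\xi_j)=0$. Identity \eqref{eq:symbol} gives $\xi_j\cdot b_j=0$, while $\Pi(\xi_j\odot Gb_j)=\omega_j-\omega_j=0$. This proves (i). Also $q_j=c_j\vartheta_j$ with $c\le c_j\le C$. By \eqref{eq:frame}, the weights $w_j=(f\cdot\vartheta_j)_+/(Nc_j)$ satisfy (ii).

In (iii), $\eta_n=j\pm l$ is a nonzero integer. For $\eta_0=\xi_j(G)\pm\xi_l(G)$, we have
\[
P(\eta_0)=\pm2jl(\omega_j\cdot\Gamma'\omega_l-\Gamma_{nn})
=\mp jl\,(\omega_j-\omega_l)\cdot\Gamma'(\omega_j-\omega_l),
\]
so $|P(\eta_0)|\ge cN^{-2}$. Since $|\eta-\eta_0|\le CN|G-\widetilde G|$, we have $|P(\eta)-P(\eta_0)|\le CN^{-3}$. Hence $|P(\eta)|\ge cN^{-2}$ for large $N$, with a smaller $c$. Define $z=\Gamma\beta$, where
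\[
\beta=\frac{(f,0)}{\eta_n}+\frac{\eta\cdot\Gamma(f,0)}{\eta_nP(\eta)}\,(-\eta',\eta_n).
\]
Then $\beta_n\eta'+\eta_n\beta'=f$ and $|z|\le CN^4|f|$. Finally, \eqref{eq:symbol} gives $\eta\cdot z=0$.
\end{proof}

The second harmonics will be controlled by the classical argument for random trigonometric sums \cite{SZ}.

\begin{lemma}\label{lem:phases}
Let $\Lambda\ge1$, and let $N$ be sufficiently large in terms of $n$ and $\Lambda$. Suppose that $d_j,\zeta_j\in\R^n$ are given for at most $\Lambda N$ indices, with $|d_j|\le\Lambda/N$ and $|\zeta_j|\le N^{100}$. There are real numbers $\psi_j$ such that
\[
\Big|\sum_jd_j\cos(\zeta_j\cdot y+\psi_j)\Big|\le N^{-9/20},\qquad y\in[-1,1]^n.
\]
\end{lemma}

\begin{proof}
Here the constants may depend on $\Lambda$. Choose the $\psi_j$ independently and uniformly in $[0,2\pi]$. For independent centered real variables with $|Z_j|\le m_j$, Hoeffding's inequality \cite{Hoeffding} states that
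\[
\mathbb P\Big(\Big|\sum_jZ_j\Big|>t\Big)\le2\exp\Big(-\frac{t^2}{2\sum_jm_j^2}\Big).
\]
Apply it to each component. At a fixed $y$, the norm of the sum exceeds $\frac12N^{-9/20}$ with probability at most $2n\exp(-cN^{1/10})$. The cube has an $N^{-101}$-net with at most $CN^{101n}$ points. For large $N$, some choice of phases therefore gives the bound $\frac12N^{-9/20}$ on the whole net. The sum has Lipschitz constant at most $\Lambda^2N^{100}$, so passing from the net to the cube adds at most $\Lambda^2/N$.
\end{proof}

\subsection{The perturbation step}

For a parameter $\lambda>0$ and a vector field $v$, define
\[
\norm v_*=\sum_{i=0}^3\lambda^{1-i}\norm{D^iv}_\infty.
\]
For a constant matrix $G\in\mathcal G$, put
\[
S_G(v)=Dv^TG+G\,Dv,\qquad Q_G(v)=\tfrac12S_G\big((Dv)v\big)+Dv^TG\,Dv.
\]
The symmetric bilinear map associated with $Q_G$ is bounded pointwise by $C\norm v_*\norm{\tilde v}_*$ on a pair $v,\tilde v$.

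\begin{lemma}\label{lem:flow}
Let $v\in C_c^\infty(\R^n;\R^n)$ satisfy $\tau:=\norm v_*\le1$, and let $\Phi$ be its flow at time $1$. Then
\begin{equation}\label{eq:flow-bounds}
|\Phi-\id|\le\tau/\lambda,\qquad |D\Phi-I|\le C\tau,\qquad |D^2\Phi|\le C\tau\lambda.
\end{equation}
Uniformly in $x\in\R^n$ and $G\in\mathcal G$,
\begin{equation}\label{eq:flow-expansion}
D\Phi^TG\,D\Phi=G+S_G(v)+Q_G(v)+O(\tau^3).
\end{equation}
\end{lemma}

\begin{proof}
Replacing $v$ by $\lambda v(\cdot/\lambda)$ reduces the assertion to $\lambda=1$. Gronwall's inequality gives \eqref{eq:flow-bounds} for the flow $\Phi_t$, $0\le t\le1$. The spatial gradient of $\partial_t^3\Phi_t=((v\cdot\nabla)^2v)\circ\Phi_t$ is $O(\tau^3)$. Taylor's formula in $t$ therefore yields
\[
D\Phi=I+Dv+\tfrac12D\big((Dv)v\big)+O(\tau^3),
\]
and \eqref{eq:flow-expansion} follows by multiplication.
\end{proof}

\begin{proposition}\label{prop:step}
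There is $\delta_*\in(0,1)$, depending only on $n$, with the following property. Let $X$ be a smooth volume-preserving diffeomorphism of $\R^n$, equal to the identity outside a compact set $K$. Suppose that $0<\delta\le\delta_*$, $M\ge1$, and
\[
\norm{DX-I}_\infty\le1/5,\qquad \norm{\Pi(g_X)}_\infty\le\delta,\qquad \norm{D^2X}_\infty\le M.
\]
Then there is a smooth volume-preserving diffeomorphism $\widetilde X$, equal to the identity outside the closed $\delta$-neighborhood of $K$, such that
\begin{equation}\label{eq:new-error}
\norm{\Pi(g_{\widetilde X})}_\infty\le\delta^{101/100}
\end{equation}
and
\begin{equation}\label{eq:new-map}
\norm{\widetilde X-X}_\infty\le\delta^4,\qquad
\norm{D\widetilde X-DX}_\infty\le\delta^{1/3},\qquad
\norm{D^2\widetilde X}_\infty\le M\delta^{-4}.
\end{equation}
\end{proposition}

\begin{proof}
Write $g=g_X$. It takes values in $\mathcal G$ and satisfies $|Dg|\le CM$. Set
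\[
N=\lceil\delta^{-1/40}\rceil,\qquad \ell=\delta^2/M,\qquad \lambda=M\delta^{-4},
\]
so that $\lambda\ell=\delta^{-2}$. We decrease $\delta_*$ finitely many times below.

\emph{Step 1: amplitudes and phases.}
Fix a real $\chi\in C_c^\infty((-1,1)^n)$ with $\sum_{m\in\Z^n}\chi(y-m)^2=1$. Put $\chi_m(x)=\chi(x/\ell-m)$ and $G_m=g(\ell m)$. Then
\begin{equation}\label{eq:freezing}
|g-G_m|\le C\delta^2\quad\text{on }\supp\chi_m.
\end{equation}
A wave is labeled by a pair $p=(m,j)$, where $m\in\Z^n$, $j\in J_\sigma$, and $\sigma\equiv m$ modulo $2$. Let $\xi_p,b_p,q_p$ be the vectors of Lemma~\ref{lem:waves} for the index $j$ and the matrix $G_m$. By part (ii) of that lemma, choose $0\le w_p\le C|\Pi(G_m)|/N$ such that, for each $m$,
\begin{equation}\label{eq:mean}
\sum_{p=(m,j)}w_pq_p=-\Pi(G_m).
\end{equation}
Define
\[
A_p=\sqrt{2w_p}\,\chi_m,\qquad \theta_p(x)=\lambda\xi_p\cdot x+\phi_p,
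\]
where the constants $\phi_p$ are chosen so that
\begin{equation}\label{eq:harmonics}
Z_m:=\sum_{p=(m,j)}w_pq_p\cos2\theta_p\quad\text{satisfies}\quad |Z_m|\le\delta N^{-9/20}\quad\text{on }\supp\chi_m.
\end{equation}
Such a choice is provided by Lemma~\ref{lem:phases}, applied for each $m$ with $x=\ell(m+y)$, $d_j=(w_pq_p/\delta,0)$, and $\zeta_j=2\lambda\ell\xi_p$. Indeed, $|d_j|\le C/N$ and $|\zeta_j|\le C\delta^{-2}N\le CN^{81}$.

The amplitude $A_p$ vanishes unless $\ell m\in K$. Each point lies in at most $CN$ of the sets $\supp A_p$, and
\begin{equation}\label{eq:amplitudes}
|D^iA_p|\le C(\delta/N)^{1/2}\ell^{-i},\qquad 0\le i\le4.
\end{equation}

\emph{Step 2: the correctors.}
Order the labels in any way. Sums over $p<r$ will run over the pairs for which $\supp A_p$ and $\supp A_r$ meet. For such a pair, $p=(m,j)$ and $r=(m',l)$, either $m=m'$ or the two lattice points differ modulo $2$. In both cases $j\ne l$. Moreover, $|G_m-G_{m'}|\le C\delta^2\le N^{-5}$. Put
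\begin{align*}
\eta_{pr}^\pm&=\xi_p\pm\xi_r,\\
y_{pr}^\pm&=\tfrac14\big((\xi_r\cdot b_p)b_r\pm(\xi_p\cdot b_r)b_p\big),\\
f_{pr}^\pm&=\Pi\big(\eta_{pr}^\pm\odot G_my_{pr}^\pm+\tfrac12(b_p\cdot G_mb_r)\,\xi_p\odot\xi_r\big).
\end{align*}
Then $|f_{pr}^\pm|\le CN^2$. Lemma~\ref{lem:waves}(iii) gives vectors $z_{pr}^\pm$ with
\begin{equation}\label{eq:corrector}
\Pi(\eta_{pr}^\pm\odot G_mz_{pr}^\pm)=-f_{pr}^\pm,\qquad
\eta_{pr}^\pm\cdot z_{pr}^\pm=0,\qquad |z_{pr}^\pm|\le CN^6.
\end{equation}

\emph{Step 3: the new map.}
Given an amplitude $A$, a phase $\theta=\lambda\eta\cdot x+\phi$ with $\eta\ne0$, and a vector $z\perp\eta$, define
\begin{equation}\label{eq:localized}
\begin{aligned}
W[A,z,\theta]&=-\frac{z\eta^T-\eta z^T}{\lambda^2|\eta|^2}\,\nabla(A\cos\theta)\\
&=\frac{A\sin\theta}{\lambda}\,z-\frac{\cos\theta}{\lambda^2|\eta|^2}(z\eta^T-\eta z^T)\nabla A.
\end{aligned}
\end{equation}
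This field is a constant antisymmetric matrix applied to a gradient, so it is divergence-free. Set $v=v_1+v_2$, where
\[
v_1=\sum_pW[A_p,b_p,\theta_p],\qquad
v_2=\sum_{p<r}\sum_\pm W[A_pA_r,z_{pr}^\pm,\theta_p\pm\theta_r].
\]
All the wave vectors have length between $1$ and $CN$. Adding absolute values at each point and using \eqref{eq:amplitudes} and \eqref{eq:corrector}, we obtain
\begin{equation}\label{eq:field-bounds}
\begin{aligned}
\norm{v_1}_*&\le CN\cdot(\delta/N)^{1/2}\cdot N^3\le C\delta^{2/5},\\
\norm{v_2}_*&\le CN^2\cdot(\delta/N)\cdot N^6\cdot N^3\le C\delta^{3/4}.
\end{aligned}
\end{equation}

Let $\Phi$ be the flow of $v$ at time $1$, and put $\widetilde X=X\circ\Phi$. This is a smooth volume-preserving diffeomorphism. The field $v$ is supported within distance $\sqrt n\,\ell\le\delta$ of $K$. By \eqref{eq:flow-bounds} and the chain rule,
\begin{gather*}
|\widetilde X-X|\le C\delta^{2/5}/\lambda,\qquad |DX\circ\Phi-DX|\le C\delta^4,\\
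|D\widetilde X-DX|\le C\delta^{2/5},\qquad |D^2\widetilde X|\le CM+C\delta^{2/5}\lambda.
\end{gather*}
These bounds imply \eqref{eq:new-map}.

\emph{Step 4: the new error.}
Fix $x$, set $G=g(x)$, and evaluate all expressions at $x$. We have $g_{\widetilde X}=D\Phi^T(g\circ\Phi)D\Phi$ and $|g\circ\Phi-G|\le C\delta^4$. By \eqref{eq:field-bounds}, the cubic remainder in \eqref{eq:flow-expansion} is $O(\delta^{6/5})$, and $Q_G(v)-Q_G(v_1)=O(\delta^{23/20})$. Hence
\begin{equation}\label{eq:metric-expansion}
g_{\widetilde X}=G+S_G(v_1)+S_G(v_2)+Q_G(v_1)+O(\delta^{23/20}).
\end{equation}

Insert the second line of \eqref{eq:localized} into the three middle terms and expand. The estimates leading to \eqref{eq:field-bounds} bound the sum of the absolute values of all the resulting terms by $C$. In these estimates, a term containing a derivative of an amplitude gains a factor $(\lambda\ell)^{-1}=\delta^2$. We may therefore treat the amplitudes as constants, with a total error $O(\delta^2)$. By \eqref{eq:freezing}, at the same cost we may replace $G$ by $G_m$ in every term containing the factor $\chi_m$.

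Lemma~\ref{lem:waves}(i) and \eqref{eq:corrector} now give
\begin{align}
\Pi(S_G(v_1))&=\sum_pA_p\,\Pi(\xi_p\odot G_mb_p)\cos\theta_p+O(\delta^2)=O(\delta^2),\label{eq:linear-one}\\
\Pi(S_G(v_2))&=-\sum_{p<r}\sum_\pm A_pA_rf_{pr}^\pm\cos(\theta_p\pm\theta_r)+O(\delta^2).\label{eq:linear-two}
\end{align}
For constant amplitudes, the relation $\xi_p\cdot b_p=0$ and the product formulas for sine and cosine give
\[
\tfrac12(Dv_1)v_1=\frac1{2\lambda}\sum_{p,r}A_pA_r(\xi_p\cdot b_r)b_p\cos\theta_p\sin\theta_r
=\frac1\lambda\sum_{p<r}\sum_\pm A_pA_ry_{pr}^\pm\sin(\theta_p\pm\theta_r)
\]
and
\begin{align*}
Dv_1^TG\,Dv_1={}&\frac12\sum_pA_p^2(b_p\cdot Gb_p)\,\xi_p\xi_p^T(1+\cos2\theta_p)\\
&+\frac12\sum_{p<r}\sum_\pm A_pA_r(b_p\cdot Gb_r)\,\xi_p\odot\xi_r\cos(\theta_p\pm\theta_r).
\end{align*}
Using \eqref{eq:mean} and the definitions of $Z_m$ and $f_{pr}^\pm$, we conclude that
\begin{equation}\label{eq:quadratic}
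\Pi(Q_G(v_1))=\sum_m\chi_m^2\big(Z_m-\Pi(G_m)\big)
+\sum_{p<r}\sum_\pm A_pA_rf_{pr}^\pm\cos(\theta_p\pm\theta_r)+O(\delta^2).
\end{equation}

The sums over pairs in \eqref{eq:linear-two} and \eqref{eq:quadratic} cancel. Since $\sum_m\chi_m^2=1$, equations \eqref{eq:metric-expansion}--\eqref{eq:quadratic} yield
\[
\Pi(g_{\widetilde X})=\sum_m\chi_m^2\big(\Pi(G-G_m)+Z_m\big)+O(\delta^{23/20}).
\]
By \eqref{eq:freezing} and \eqref{eq:harmonics}, the right-hand side has norm at most $\delta^{1+9/800}+C\delta^{23/20}$. As $9/800>1/100$, this proves \eqref{eq:new-error} for small $\delta_*$.
\end{proof}

\subsection{Iteration and the H\"older estimate}

\begin{proof}[Proof of Proposition~\ref{prop:maps}]
Let $X_0$ be the flow of $v_0$ at time $t$. Then $\norm{X_0-\id}_{C^2}=O(t)$ and $\norm{X_0-\id-tv_0}_\infty=O(t^2)$. Choose $C_0>0$, depending on $v_0$, so that $\norm{\Pi(g_{X_0})}_\infty\le\delta_0:=C_0t$ for small $t$. Set $M_0=1$ and
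\[
\delta_{\nu+1}=\delta_\nu^{101/100},\qquad M_{\nu+1}=M_\nu\delta_\nu^{-4},\qquad \nu\ge0.
\]
Summing the geometric series of exponents gives
\begin{equation}\label{eq:frequency-growth}
M_{\nu+1}\le\delta_\nu^{-404}.
\end{equation}
For every $\beta>0$, we also have $\sum_\nu\delta_\nu^\beta\le C_\beta\delta_0^\beta$ when $\delta_0\le1/2$.

Take $t$ so small that $\delta_0\le\delta_*$, $\norm{D^2X_0}_\infty\le1$, and
\[
\norm{DX_0-I}_\infty+\sum_\nu\delta_\nu^{1/3}\le\frac15,\qquad
\sum_\nu\delta_\nu<\operatorname{dist}(\supp v_0,\partial B).
\]
Proposition~\ref{prop:step} can then be applied repeatedly, with parameters $\delta_\nu,M_\nu$. It gives maps $X_\nu$ which all equal the identity outside one compact subset of $B$. Interpolation between the last two bounds in \eqref{eq:new-map}, together with \eqref{eq:frequency-growth}, gives
\[
\norm{DX_{\nu+1}-DX_\nu}_{C^{\alpha_0}}
\le C\delta_\nu^{(1-\alpha_0)/3}M_{\nu+1}^{\alpha_0}
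\le C\delta_\nu^{(1-\alpha_0)/3-404\alpha_0}\le C\delta_\nu^{1/10}.
\]
Thus $X_\nu-\id$ converges in $C^{1,\alpha_0}$. The limit map $X^t$ satisfies \eqref{eq:geometric}, and it is a diffeomorphism because $\norm{DX^t-I}_\infty\le1/5$. Finally,
\[
\norm{X^t-X_0}_\infty\le C\delta_0^4,\qquad \norm{X^t-X_0}_{C^{1,\alpha_0}}\le C\delta_0^{1/10},
\]
which proves \eqref{eq:maps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:maps} with any nonzero divergence-free $v_0\in C_c^\infty(B;\R^n)$. By the first assertion in \eqref{eq:maps}, $X^t\ne\id$ for small $t$. Lemma~\ref{lem:reduction} gives $s$ and $a\not\equiv1$ satisfying \eqref{eq:exact-wave}. The inverse of $X^t$ has Lipschitz constant at most $5/4$. Hence the second assertion in \eqref{eq:maps} implies that $\norm{a-1}_{C^{\alpha_0}}$ and $\norm{s-x_n}_{C^{1,\alpha_0}}$ tend to zero with $t$. For $k>0$, the function $\e^{\ii ks}$ solves \eqref{eq:scattering} and equals the incident wave outside $B$.
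\end{proof}

\section{Layered backgrounds and time-dependent data}\label{sec:layered}

The same map produces an invisible perturbation of any layered medium.

\begin{corollary}\label{cor:layered}
Let $a_0\in L^\infty(\R)$ be real and have a positive lower bound. With $a$ and $s$ as constructed above, put $\tilde a=a_0(s)\,a$. Then $\tilde a=a_0(x_n)$ outside $B$, and the two coefficients differ on a set of positive measure.

Let $m\in\{1,2\}$, let $\mathcal I$ be an open time interval, and let $h\in L^2_{\rm loc}(\mathcal I;H^1_{\rm loc}(\R))$ solve $\partial_t^mh=\partial_z(a_0\partial_zh)$. Then $U(x,t)=h(s(x),t)$ solves
\[
\partial_t^mU=\Div(\tilde a\nabla U)\quad\text{in }\R^n\times\mathcal I
\]
and agrees with the background solution $h(x_n,t)$ outside $B$. If $a_0$ is Lipschitz continuous, then $\norm{\tilde a-a_0(x_n)}_{C^{\alpha_0}}$ can be made arbitrarily small.
\end{corollary}

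\begin{proof}
We have $\tilde a\nabla U=(a_0\partial_zh)(s,t)\,a\nabla s$. By \eqref{eq:transfer} and $\det DX=1$, the weak equation for $U$ with test function $\varphi(x,t)$ is the weak equation for $h$ with test function $\varphi(X(y),t)$, integrated over $y'$.

Suppose that $\tilde a=a_0(x_n)$ almost everywhere. Take the stationary solution $h(z)=\int_0^za_0^{-1}$. Then $h(s)$ and $h(x_n)$ solve the same elliptic Dirichlet problem in $B$, so they coincide. Since $h$ is strictly increasing, $s=x_n$. Hence $a=|\nabla s|^{-2}\equiv1$, a contradiction.

For Lipschitz $a_0$, the function $a_0(s)-a_0(x_n)$ is arbitrarily small in the supremum norm and remains bounded in the Lipschitz norm. Interpolation gives the last assertion.
\end{proof}

For $a_0=1$ and $m=2$, an incident pulse $f(t-x_n)$ with any profile $f\in H^1_{\rm loc}(\R)$ produces the wave $f(t-s(x))$. Thus near-field measurements over an unlimited time interval also fail to detect the medium.

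\section{Maxwell's equations}\label{sec:maxwell}

\subsection{Invisible isotropic media}

For positive scalar permittivity $\varepsilon$ and permeability $\mu$ on $\R^3$, consider
\begin{equation}\label{eq:maxwell}
\curl E=\ii k\mu H,\qquad \curl H=-\ii k\varepsilon E.
\end{equation}

\begin{theorem}\label{thm:maxwell}
Let $B\subset\R^3$ be an open ball and let $\gamma>0$. There are positive functions $\varepsilon,\mu\in C^{\alpha_0}(\R^3)$, independent of $k$ and equal to $1$ outside a compact subset of $B$, such that
\[
0<\norm{\varepsilon-1}_{C^{\alpha_0}}+\norm{\mu-1}_{C^{\alpha_0}}<\gamma
\]
and, for every $k\in\C$, system \eqref{eq:maxwell} has a continuous distributional solution equal to $(\e^{\ii kx_3}e_1,\e^{\ii kx_3}e_2)$ outside $B$.
\end{theorem}

Here all three columns of $DX$ must be orthogonal, while the volume constraint is dropped.

\begin{proposition}\label{prop:orthogonal}
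For $n=3$ and any $v_0\in C_c^\infty(B;\R^3)$, Proposition~\ref{prop:maps} holds with \eqref{eq:geometric} replaced by the condition that $g_{X^t}$ is diagonal.
\end{proposition}

\begin{proof}
Redefine $\Pi(G)=(G_{12},G_{13},G_{23})$. It suffices to prove Proposition~\ref{prop:step} for this $\Pi$, with volume preservation omitted from the hypothesis and the conclusion.

Split $\{1,\dots,48N\}$ into eight sets $J_\sigma$ of equal size. Assign to each index $j$ a pair $i<i'$ in $\{1,2,3\}$ and a sign, so that each of the six possibilities occurs $N$ times in every $J_\sigma$. Put
\[
\xi_j=j(e_i\pm e_{i'}),\qquad b_j=j^{-1}G^{-1}(e_i\mp e_{i'}).
\]
The matrix $\xi_j\odot Gb_j=2(e_ie_i^T-e_{i'}e_{i'}^T)$ is diagonal. The only nonzero entry of $q_j$ is in position $(i,i')$, and it equals $\pm c_j$ with $c\le c_j\le C$. Hence parts (i) and (ii) of Lemma~\ref{lem:waves} hold, with $f\in\R^3$, except for the relation $\xi_j\cdot b_j=0$.

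Let $j\ne l$ and $\eta=\xi_j\pm\xi_l$. We claim that $|\eta|\ge1$ and that $\Pi(\eta\odot\beta)=f$ has a solution with $|\beta|\le CN^2|f|$ whenever $f$ is a multiple of $\Pi(\xi_j\odot\xi_l)$. Suppose first that $j$ and $l$ have the same pair $(i,i')$. Then $\eta$ lies in the span of $e_i,e_{i'}$, its component $\eta_i$ is a nonzero integer, and only the entry $f_{ii'}$ can be nonzero. We take $\beta=(f_{ii'}/\eta_i)e_{i'}$. If the pairs are different, all three components of $\eta$ are nonzero integers. The linear map $\beta\mapsto\Pi(\eta\odot\beta)$ has determinant $-2\eta_1\eta_2\eta_3$, and the claim follows from Cramer's rule.

In the proof of Proposition~\ref{prop:step}, now use
\[
W[A,z,\theta]=\lambda^{-1}Az\sin\theta,\qquad \Phi=\id+v.
\]
The map $\Phi$ is a diffeomorphism for small $\delta$. It satisfies \eqref{eq:flow-bounds} and the exact identity
\[
D\Phi^TG\,D\Phi=G+S_G(v)+Dv^TG\,Dv.
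\]
Accordingly, set $Q_G(v)=Dv^TG\,Dv$ and $y_{pr}^\pm=0$. Each $f_{pr}^\pm$ is then a multiple of $\Pi(\xi_p\odot\xi_r)$, so the claim supplies the correctors $z_{pr}^\pm=G_m^{-1}\beta$. In Step~1, Lemma~\ref{lem:phases} is applied with $d_j=w_pq_p/\delta\in\R^3$. The relations $\xi_p\cdot b_p=0$ and $\eta_{pr}^\pm\cdot z_{pr}^\pm=0$ were used only in \eqref{eq:localized} and in the computation of $(Dv_1)v_1$, and neither now occurs. Steps~1--4 therefore give \eqref{eq:new-error} and \eqref{eq:new-map} with the same exponents. The iteration is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maxwell}]
Take $X=X^t\ne\id$ from Proposition~\ref{prop:orthogonal}, and put $Y=X^{-1}$ and $h_i=|\partial_iX|\circ Y$. The vectors $h_i\nabla Y_i$ form a positively oriented orthonormal frame. Define
\[
\varepsilon=\frac{h_1}{h_2h_3},\qquad \mu=\frac{h_2}{h_1h_3},\qquad
E=\e^{\ii kY_3}\nabla Y_1,\qquad H=\e^{\ii kY_3}\nabla Y_2.
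\]
Then
\begin{equation}\label{eq:cross}
\nabla Y_3\times\nabla Y_1=\mu\nabla Y_2,\qquad \nabla Y_3\times\nabla Y_2=-\varepsilon\nabla Y_1.
\end{equation}
For $C^1$ functions, $\curl(f\nabla g)=\nabla f\times\nabla g$ in distributions. Thus \eqref{eq:cross} gives \eqref{eq:maxwell}. The smallness and support assertions follow from those for $X^t$.

If $\varepsilon=\mu=1$, the fields are analytic for $k>0$ and hence equal the plane wave everywhere. Letting $k\to0$ gives $\nabla Y_1=e_1$ and $\nabla Y_2=e_2$, and then $Y_3=x_3$. This contradicts $X\ne\id$.
\end{proof}

\subsection{An exact carpet cloak}

A plane wave at normal incidence on the perfectly conducting plane $\{x_3=0\}$ has the total field
\begin{equation}\label{eq:mirror}
E^0=(\e^{-\ii kx_3}-\e^{\ii kx_3})e_1,\qquad H^0=-(\e^{-\ii kx_3}+\e^{\ii kx_3})e_2.
\end{equation}

\begin{corollary}\label{cor:carpet}
Let $K\subset\{x_3\ge0\}$ be compact and let $\gamma>0$. There are a $C^{1,\alpha_0}$ domain $D$, with $\overline D\cap K=\emptyset$, and positive H\"older continuous $\varepsilon,\mu$, with $|\varepsilon-1|+|\mu-1|<\gamma$, having the following properties. Outside some ball, $D$ coincides with $\{x_3>0\}$ and $\varepsilon=\mu=1$. For every $k$, system \eqref{eq:maxwell} has a solution in $D$ which satisfies $E=0$ on $\partial D$ and equals \eqref{eq:mirror} outside that ball.
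\end{corollary}

\begin{proof}
In the preceding proof, take $B$ centered at the origin and $v_0=e_3$ near the origin. Let $D=\{Y_3>0\}$. By \eqref{eq:cross}, the fields
\[
E=(\e^{-\ii kY_3}-\e^{\ii kY_3})\nabla Y_1,\qquad H=-(\e^{-\ii kY_3}+\e^{\ii kY_3})\nabla Y_2
\]
have the required properties. By \eqref{eq:maps}, $Y_3=x_3-t+O(t^2)$ near the origin. For small $t$, the ball $\{|x|\le t/2\}$ is therefore disjoint from $\overline D$. Replace $Y$ by $RY(\cdot/R)$, with $R$ so large that $K\subset\{|x|\le Rt/2\}$. This dilation does not change the ranges of $\varepsilon$ and $\mu$.
\end{proof}

\section{Rigidity above the exponent one third}\label{sec:rigidity}

Throughout this section $n\ge2$ and $L=\Div(a\nabla)$.

\subsection{Characterization of invisible media}

We first show that \eqref{eq:system} describes every medium that is invisible on a band of frequencies. The combination $u_2-u_1^2/2$ used below also determines the sign of the Burnett coefficient in periodic homogenization; see \cite{COV}.

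\begin{proposition}\label{prop:characterization}
For an admissible $a$, the following are equivalent.
\begin{enumerate}[(i)]
\item The coefficient $a$ is invisible at infinitely many wave numbers in a bounded interval.
\item System \eqref{eq:system} has a real solution $s\in H^1_{\rm loc}(\R^n)$ equal to $x_n$ outside a compact set.
\item The coefficient $a$ is invisible at every $k>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
If (ii) holds, then $s$ is Lipschitz continuous, and the chain rule gives \eqref{eq:exact-wave}. Thus (ii) implies (iii), which implies (i).

Assume (i), and fix an open ball $B$ containing $\supp(a-1)$. By analyticity, a solution that equals the incident wave near infinity equals it throughout $\R^n\setminus B$. When $k^2$ is not a Dirichlet eigenvalue of $-L$ in $B$, let $U_k$ solve $(L+k^2)U_k=0$ in $B$ with boundary values $\e^{\ii kx_n}$, and extend it by $\e^{\ii kx_n}$ outside $B$. This family is meromorphic in $k\in\C$, with values in $H^1_{\rm loc}(\R^n)$, and is holomorphic near $k=0$.

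The pairing of $(L+k^2)U_k$ with any test function on $\R^n$ is meromorphic in $k$. By (i), it has infinitely many zeros in a bounded set, so it vanishes identically. Expanding $U_k=\sum_{m\ge0}(\ii k)^mu_m$ at $k=0$ gives
\[
Lu_m=u_{m-2}\quad\text{in }\R^n,\qquad u_m=x_n^m/m!\quad\text{outside }B,
\]
where $u_{-1}=u_{-2}=0$. Uniqueness for the Dirichlet problem shows that the $u_m$ are real and that $u_0=1$. Put $s=u_1$. This function is locally bounded by the maximum principle, so $w=u_2-s^2/2$ belongs to $H^1(\R^n)$ and vanishes outside $B$.

Integrate over a ball $B'$ containing $\overline B$. Write $\doteq$ for equality up to the boundary terms in Green's formula on $\partial B'$. These terms involve only the exterior values of the $u_m$ and are the same as for the coefficient $1$. We have
\begin{align*}
\int a|\nabla u_2|^2&\doteq-\int u_2=-\int Lu_4\doteq0,\\
\int a\nabla u_2\cdot\nabla(s^2)&\doteq-\int s^2=-\int s\,Lu_3\doteq\int a\nabla s\cdot\nabla u_3\doteq0,\\
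\int as^2|\nabla s|^2&=\frac13\int a\nabla s\cdot\nabla(s^3)\doteq0.
\end{align*}
The integral $\int a|\nabla w|^2$ is the first of these minus the second plus the third. It therefore has the same value as for the coefficient $1$, for which $w=0$. Hence $u_2=s^2/2$. Applying $L$ and using $Ls=0$ gives $1=a|\nabla s|^2$.
\end{proof}

\subsection{Conservation of energy}

The exponent $1/3$ comes from the commutator argument of \cite{CET}, which was extended to general conservation laws in \cite{GMS}. We give the details for our equation.

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Let $s$ be given by Proposition~\ref{prop:characterization}, and put $p=\nabla s$. Weak solutions of $Ls=0$ with $a\in C^\alpha$ are locally of class $C^{1,\alpha}$; see \cite[Section~8.11]{GT}. Thus $p\in C^\alpha(\R^n)$. Moreover, $p=e_n$ outside a compact set, and $|p|=a^{-1/2}$ has a positive lower bound. Define
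\[
F(p)=\frac p{|p|^2},\qquad T(p)=p_nF(p)-(\log|p|)\,e_n.
\]
System \eqref{eq:system} gives $\Div F(p)=0$. We claim that $\Div T(p)=0$.

Let a superscript $r$ denote mollification at scale $r$. For small $r$, the field $p^r$ is a smooth gradient bounded away from zero. Since $\nabla p_n^r=\partial_np^r$,
\[
\Div T(p^r)=p_n^r\Div F(p^r)=p_n^r\Div R_r,\qquad R_r=F(p^r)-F(p)^r.
\]
Expand $F(p(y))$ about $p^r(x)$ for $|y-x|\le r$. The linear term has mean zero under the mollifier, so $|R_r|\le Cr^{2\alpha}$. Also $|\nabla p^r|\le Cr^{\alpha-1}$. Here $C$ depends on $p$. For every test function $\varphi$, it follows that
\[
\Big|\int T(p^r)\cdot\nabla\varphi\,dx\Big|=\Big|\int R_r\cdot\nabla(p_n^r\varphi)\,dx\Big|\le C_\varphi r^{3\alpha-1}.
\]
Letting $r\to0$ proves the claim.

The field $V=F(p)-T(p)$ is continuous and divergence-free. It is compactly supported because $F(e_n)=T(e_n)$. Consequently,
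\begin{equation}\label{eq:flux}
\int_{\R^{n-1}}V_n(x',t)\,dx'=0,\qquad t\in\R.
\end{equation}
Let $\theta$ be the angle between $p$ and $e_n$. Where $\theta\le\pi/4$, put $\rho=\cos\theta/|p|>0$. Then
\begin{equation}\label{eq:relative-energy}
V_n=\rho-\cos^2\theta+\log|p|=(\rho-1-\log\rho)+(\sin^2\theta+\log\cos\theta).
\end{equation}
The first bracket is nonnegative and vanishes only for $\rho=1$. The second vanishes at $\theta=0$ and is strictly increasing on $[0,\pi/4]$. Thus $V_n\ge0$ in this range, with equality only for $p=e_n$.

Let $t_*$ be the supremum of those $t$ for which $p=e_n$ on $\{x_n\le t\}$. All sufficiently negative $t$ have this property. Suppose that $t_*$ is finite. By uniform continuity, $\theta\le\pi/4$ on $\{x_n\le t_*+h\}$ for some $h>0$. Equations \eqref{eq:flux} and \eqref{eq:relative-energy} then give $p=e_n$ on this larger half-space, a contradiction. Hence $p\equiv e_n$ and $a=|p|^{-2}\equiv1$.
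\end{proof}

\end{document}
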